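\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ent}{\mathsf{H}}

\title{Nearly optimal Ramsey bounds for degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $d$-degenerate if each of its subgraphs has a vertex of degree at most $d$. Sudakov conjectured that every $d$-degenerate graph $H$ on $n$ vertices has Ramsey number $r(H)\le 2^{O(d)}n$. The best linear bound in the literature is $2^{O(d^2)}n$. We prove that, for every fixed $\epsilon>0$,
\[
r(H)\le \max\big\{n^{1+\epsilon},\,2^{O(d(\log\log d)^7)}\big\}.
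\]

Conlon, Fox and Sudakov conjectured that $\log r(H)=\Theta(d+\log n)$ for every graph $H$ with $n$ vertices and degeneracy $d$. This was known up to a factor of order $\log^2 d$. We prove it up to a factor of $(\log\log d)^{2+o(1)}$.
\end{abstract}

\section{Introduction}

The {\it Ramsey number} $r(H)$ of a graph $H$ is the least $N$ for which each red-blue coloring of the edges of $K_N$ contains a monochromatic copy of $H$. For complete graphs it is exponential in the number of vertices \cite{E47,ES35}. For sparse graphs it is far smaller. Answering a question of Burr and Erd\H{o}s \cite{BE75}, Chv\'atal, R\"odl, Szemer\'edi and Trotter \cite{CRST83} showed that $r(H)\le c(\Delta)n$ if $H$ has $n$ vertices and maximum degree $\Delta$. Graham, R\"odl and Ruci\'nski \cite{GRR00,GRR01} proved that $2^{\Omega(\Delta)}\le c(\Delta)\le 2^{O(\Delta\log^2\Delta)}$. Conlon, Fox and Sudakov \cite{CFS12} removed one of the logarithms, and Dragani\'c and Sudakov \cite{DS26} recently removed the other.

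For general graphs, the relevant measure of sparseness is believed to be the degeneracy. A graph is {\it $d$-degenerate} if each of its subgraphs has a vertex of degree at most $d$, and its {\it degeneracy} is the least such $d$. A random coloring shows that a graph $H$ with $n$ vertices and degeneracy $d$ satisfies
\begin{equation}\label{lower}
r(H)\ge \max\{n,\,2^{d/2-1}\}.
\end{equation}
Burr and Erd\H{o}s conjectured that $r(H)$ is linear in $n$ for each fixed $d$. After the nearly linear bounds of Kostochka and Sudakov \cite{KS03} and Fox and Sudakov \cite{FS09}, this was proved by Lee \cite{L17}, with a constant which is doubly exponential in $d$. Sudakov \cite{S11} conjectured that in fact $r(H)\le 2^{O(d)}n$. Chen and Lin \cite{CL26} recently obtained $r(H)\le 2^{O(d^2)}n$, a bound which is also noted in \cite{DS26} for large $n$.

Our first result has an almost optimal dependence on both $d$ and $n$.

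\begin{theorem}\label{main1}
For every $\epsilon>0$ there is a constant $C$ such that, for all $d\ge 100$, every $d$-degenerate graph $H$ on $n$ vertices satisfies
\[
r(H)\le \max\big\{n^{1+\epsilon},\,2^{Cd(\log\log d)^7}\big\}.
\]
\end{theorem}

In particular, $r(H)=n^{1+o(1)}$ whenever the degeneracy of $H$ is at most $\log n/(\log\log\log n)^8$. The bound of Chen and Lin gives this conclusion for degeneracy $o(\sqrt{\log n})$. By \eqref{lower}, the conclusion fails for every graph of degeneracy at least $4\log n$.

Conlon, Fox and Sudakov \cite[Conjecture 2.16]{CFS15} proposed that \eqref{lower} gives the Ramsey number of every graph up to a polynomial, that is, that $\log r(H)=\Theta(d+\log n)$. The method of Graham, R\"odl and Ruci\'nski shows that this is true up to a factor $O(\log^2 d)$. We reduce this factor exponentially.

\begin{theorem}\label{main2}
There is a constant $C$ such that, for all $d\ge100$, every $d$-degenerate graph $H$ on $n$ vertices satisfies
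\[
\log r(H)\le C\,(d+\log n)\,(\log\log d\cdot\log\log\log d)^2 .
\]
\end{theorem}

These theorems do not settle either conjecture. Both lose a power of $\log\log d$ in the exponent, and Theorem \ref{main1} is not linear in $n$.

The proofs start from the dichotomy of \cite{GRR00}. Either a color has positive density between all large pairs of sets, and then it contains $H$, or one can find a large pair of sets between which it is sparse. One logarithm is usually lost in making the density of such a pair as small as $1/d$. A second is lost in splitting pairs repeatedly until there are about $d$ sets.

We prove two new embedding lemmas, one for each loss. The first, Lemma \ref{denselemma}, turns a set in which one color has density $L^{-9}$ into a pair in which the other color has density $e^{-L}$. The second, Lemma \ref{joinlemma}, allows us to stop splitting when there are only polylogarithmically many sets. Both rest on a potential function which measures how evenly the candidate images of a vertex can be weighted.

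Section \ref{sec:pairs} collects the standard tools. We introduce the potential in Section \ref{sec:potential} and prove the two embedding lemmas in Sections \ref{sec:dense} and \ref{sec:join}. The theorems are deduced in Section \ref{sec:proof}, and we end with some remarks. All logarithms are natural unless a base is shown. We ignore rounding when it has no effect on the argument, and we have not tried to optimize constants.

\section{Sparse pairs and sparse sets}\label{sec:pairs}

It is convenient to allow loops in host graphs. Given a coloring of $K_N$, we add a red loop at each vertex, so that every ordered pair of vertices is adjacent in exactly one color. Embeddings are injective, so they never use a loop.

We write $\Gamma(x)$ for the neighborhood of a vertex $x$ and $\Gamma(Q)$ for the common neighborhood of a set $Q$. For nonempty vertex sets $A$ and $B$, which may overlap, $d(A,B)$ is the proportion of pairs in $A\times B$ that are adjacent. When the vertices of $H$ are ordered, the earlier neighbors of a vertex are called its {\it parents}. A $d$-degenerate graph has an ordering in which every vertex has at most $d$ parents.

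\begin{definition}
A vertex set $U$ is {\it $(t,c)$-dense} if $d(A,B)\ge c$ for all $A,B\subset U$ with $|A|,|B|\ge e^{-t}|U|$.
\end{definition}

If $U$ is $(t,c)$-dense and $B\subset U$ has at least $e^{-t}|U|$ elements, then fewer than $e^{-t}|U|$ vertices of $U$ have fewer than $c|B|$ neighbors in $B$. We use this without further comment.

The lemmas of this section are variants of known arguments, mainly from \cite{GRR00}. We include proofs in the form that we need.

\begin{lemma}\label{greedy}
Let $U$ be $(s,c)$-dense and let $F$ be a $d$-degenerate graph with maximum degree at most $\Delta$, where $\Delta\ge1$. Let $T\subset U$ satisfy $|T|+|V(F)|\le n$. Suppose that each $v\in V(F)$ is given a set $C_v\subset U$ with $c^d|C_v|\ge \Delta e^{-s}|U|+n$. Then $F$ has an embedding which maps each $v$ into $C_v\setminus T$.
\end{lemma}

\begin{proof}
Embed the vertices in an order in which each has at most $d$ parents. The candidates for $v$ are the vertices of $C_v$ adjacent to the images of all its embedded parents. We ensure that each parent leaves at least a $c$-fraction of the candidates, so that every vertex always has at least $\Delta e^{-s}|U|+n$ of them. When a vertex is embedded, this requirement rules out at most $\Delta e^{-s}|U|$ of its candidates. Fewer than $n$ others are in $T$ or already used, so a suitable image exists.
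\end{proof}

Part (ii) of the next lemma is needed only for Theorem \ref{main1}. Its proof uses dependent random choice (see \cite{FS11}).

\begin{lemma}\label{base}
Let $H$ be a $d$-degenerate graph on $n$ vertices, where $d\ge1$. Let $0<c\le1/2$ and let $U$ be an $(s,c)$-dense set with $ne^{2s}\le |U|\le e^k$. Then $U$ contains a copy of $H$ if either
\[
\text{\rm (i)}\ \ s\ge d\log(1/c)+\log 2n
\qquad\text{or}\qquad
\text{\rm (ii)}\ \ s^3\ge 2000\,dk^2\log(1/c).
\]
\end{lemma}

\begin{proof}
In case (i), apply Lemma \ref{greedy} with $C_v=U$ and $\Delta=n$.

In case (ii), note that $s\le k$ and hence $s\ge 2000d\log(1/c)$. Put $\Delta=4de^{s/8}$ and $X_1=V(H)$. Given $X_i$, start with the vertices of degree more than $\Delta$ in $H[X_i]$. There are at most $e^{-s/8}|X_i|/2$ of them. Repeatedly add any vertex of $X_i$ with at least $2d$ neighbors in the current set, and call the final set $X_{i+1}$. Since every set $X$ spans at most $d|X|$ edges, the set at most doubles in size. Thus $|X_{i+1}|\le e^{-s/8}|X_i|$, and $X_{m+1}$ is empty for some $m\le 9k/s$. Every vertex of $B_i=X_i\setminus X_{i+1}$ has fewer than $2d$ neighbors in $X_{i+1}$ and at most $\Delta$ neighbors in $B_i$.

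Let $q=\lceil 16dk/s\rceil$, so that $(q+1)m\log(1/c)\le 162\,dk^2\log(1/c)/s^2\le s/8$. We construct sets $U=U_1\supset\dots\supset U_m$ with
\[
|U_i|\ge c^{(q+1)(i-1)}|U|\ge e^{-s/8}|U|
\]
such that every $2d$-tuple of vertices of $U_{i+1}$ has at least $e^{-s/8}|U_i|$ common neighbors in $U_i$. Given $U_i$, let $Y$ be the common neighborhood in $U_i$ of $q$ independent uniformly random vertices of $U_i$. As $d(U_i,U_i)\ge c$, convexity gives $\EE|Y|\ge c^q|U_i|$. The expected number of $2d$-tuples in $Y$ with too few common neighbors is at most $e^{2dk}e^{-qs/8}\le1$. Delete one vertex from each such tuple. For some outcome, this leaves a set $U_{i+1}$ of size at least $c^q|U_i|-1\ge c^{q+1}|U_i|$.

Now embed $B_m,\dots,B_1$ in this order, placing $B_i$ in $U_i$. For $v\in B_i$, let $C_v$ be the set of vertices of $U_i$ adjacent to the images of all neighbors of $v$ in $X_{i+1}$. Then $|C_v|\ge e^{-s/4}|U|$, so
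\[
c^d|C_v|\ge e^{-s/2}|U|\ge \Delta e^{-s}|U|+n .
\]
Hence Lemma \ref{greedy} applies, with $T$ the set of vertices already used.
\end{proof}

If no large set is dense, we can split repeatedly and obtain many sets with few edges between them.

\begin{lemma}\label{tree}
Let $j\ge0$ be an integer, and call a subset of $U$ large if it has at least $e^{-j(s+1)}|U|$ elements. Suppose that no large set is $(s,c)$-dense, and that a nonempty subset $W^*\subset W$ is specified for each large set $W$. Then there are large sets $W_1,\dots,W_{2^j}$ with $d(W_a^*,W_b^*)\le 2^{j+1}c$ for all $a\ne b$.
\end{lemma}

\begin{proof}
We use induction on $j$, taking $W_1=U$ when $j=0$. For $j\ge1$, choose $A,B\subset U$ with $|A|,|B|\ge e^{-s}|U|$ and $d(A,B)<c$. At least half the vertices of $A$ have at most $2c|B|$ neighbors in $B$. Applying the induction hypothesis to the set of these vertices gives $W_1,\dots,W_{2^{j-1}}$.

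For each $a\le 2^{j-1}$, at most $2^{-j}|B|$ vertices of $B$ have more than $2^{j+1}c|W_a^*|$ neighbors in $W_a^*$. After we delete all such vertices, at least half of $B$ remains. Applying the induction hypothesis to what remains gives the other $2^{j-1}$ sets.
\end{proof}

\begin{lemma}\label{sparseset}
Let $s\ge1$, $0<\rho\le10^{-7}$ and $|U|\ge\rho^{-7s}$. Suppose that no subset of $U$ of size at least $\rho^{5s}|U|$ is $(s,\rho^3)$-dense. Then there is a set $U'\subset U$ with $|U'|\ge\rho^{5s}|U|$ such that every vertex of $U'$ has at most $\rho|U'|$ neighbors in $U'$.
\end{lemma}

\begin{proof}
Choose $j$ with $1000/\rho\le 2^j<2000/\rho$ and put $m=e^{-j(s+1)}|U|$. Then $m\ge4\rho^{5s}|U|\ge2000/\rho$. Apply Lemma \ref{tree} with $W^*=W$, and let $\sigma$ be the average of the uniform measures on the resulting $2^j$ sets. We have $\sigma(x)\le1/m$ for all $x$. Two independent samples from $\sigma$ are adjacent with probability at most $2^{-j}+2^{j+1}\rho^3\le\rho/500$.

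Select each $x$ independently with probability $m\sigma(x)$. The selected set has expected size $m$, and its expected number of ordered adjacent pairs is at most $\rho m^2/500+m\le\rho m^2/400$. By the inequalities of Chebyshev and Markov, some outcome $U_0$ has at least $m/2$ vertices and at most $\rho m^2/200\le\rho|U_0|^2/50$ ordered adjacent pairs. Fewer than half of its vertices have more than $\rho|U_0|/2$ neighbors in $U_0$. Deleting them gives $U'$.
\end{proof}

Taking $\rho$ of order $1/d$ in Lemmas \ref{base}(i) and \ref{sparseset}, and then embedding $H$ greedily in the other color, gives $\log r(H)=O((d\log d+\log n)\log d)$. This is the bound mentioned in the introduction.

\section{A potential for candidate sets}\label{sec:potential}

The greedy embedding records only the size of each candidate set $C$. We will need more. We want $C$ to carry a probability measure which gives little weight to most members of a prescribed family of sets, typically the non-neighborhoods of vertices that will be used later.

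Jaffe and Naylor \cite{JN26} pursued a similar aim for bounded-degree graphs with few triangles. They pass to a subset of each neighborhood on which $\Delta$ given averages are nearly unchanged. Our family is exponentially large, so we use an entropy functional instead.

Write $D(\nu\|\mu)=\sum_y\nu(y)\log(\nu(y)/\mu(y))$ for relative entropy and $\Ent(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho)$ for binary entropy. We use the convexity and nonnegativity of $D$, the log-sum inequality, and the standard bounds
\begin{equation}\label{facts}
\sum_y\big(\sqrt{\nu(y)}-\sqrt{\mu(y)}\big)^2\le D(\nu\|\mu)
\qquad\text{and}\qquad
\nu(E)\log\frac1{\mu(E)}\le D(\nu\|\mu)+\log2 ,
\end{equation}
the second of which holds for every event $E$.

Throughout this section, $U$ is a $(t,c)$-dense set and $\mu$ is the uniform measure on $U$. We fix parameters $\beta,p>0$ and a probability distribution $\pi$ on subsets of $U$. The sets in the support of $\pi$ are called {\it tests}.

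\begin{definition}
For a probability measure $\nu$ on $U$, let
\[
\Psi(\nu)=D(\nu\|\mu)+\frac\beta p\log\EE_{S\sim\pi}\,e^{p\nu(S)} .
\]
The {\it potential} $\Phi(C)$ of a nonempty set $C\subset U$ is the minimum of $\Psi(\nu)$ over all $\nu$ supported on $C$. The minimizer is unique by strict convexity, and we denote it by $\nu_C$. We set $\Phi(\emptyset)=\infty$.
\end{definition}

The potential has a dual description. For a probability distribution $\lambda$ on the tests, put
\[
f_\lambda(y)=\sum_{S\ni y}\lambda(S),\qquad W_\lambda(y)=\mu(y)e^{-\beta f_\lambda(y)},
\]
and define
\begin{align*}
J(\nu,\lambda)&=D(\nu\|\mu)+\beta\sum_S\lambda(S)\nu(S)-\frac\beta pD(\lambda\|\pi)\\
&=\sum_y\nu(y)\log\frac{\nu(y)}{W_\lambda(y)}-\frac\beta pD(\lambda\|\pi).
\end{align*}
For fixed $\nu$, the maximum of $J$ is $\Psi(\nu)$. It is attained when $\lambda(S)$ is proportional to $\pi(S)e^{p\nu(S)}$. For fixed $\lambda$, the minimum of $J$ over $\nu$ supported on $C$ is
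\[
g_C(\lambda)=-\log W_\lambda(C)-\frac\beta pD(\lambda\|\pi).
\]
It is attained when $\nu$ is proportional to $W_\lambda$ on $C$.

Since $J$ is convex in $\nu$ and concave in $\lambda$, the function $g_C$ is concave, and the minimax theorem gives a saddle point $(\nu_C,\lambda_C)$. Thus $\Phi(C)=\max_\lambda g_C(\lambda)=g_C(\lambda_C)$. The distribution $\lambda_C$ is positive on every test, and for every $\lambda$ we have
\begin{equation}\label{saddle}
J(\nu_C,\lambda)=\Phi(C)-\frac\beta pD(\lambda\|\lambda_C).
\end{equation}

\begin{lemma}\label{basic}
We have $\Phi(U)\le\beta\max_S\mu(S)$, the maximum being over all tests. Moreover, every nonempty $C\subset U$ satisfies the following.
\begin{itemize}
\item[\rm(a)] $|C|\ge e^{-\Phi(C)}|U|$, and $\nu_C(y)\le e^{\beta+\Phi(C)}/|U|$ for all $y$.
\item[\rm(b)] $\PP_{S\sim\pi}\big(\nu_C(S)\ge\alpha\big)\le e^{p(\Phi(C)/\beta-\alpha)}$ for all $\alpha$.
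\end{itemize}
\end{lemma}

\begin{proof}
The first assertion follows from $\Phi(U)\le\Psi(\mu)$. Both terms of $\Psi(\nu_C)$ are nonnegative, so each is at most $\Phi(C)$. The bound on the first term gives $\log(1/\mu(C))\le\Phi(C)$. As $\nu_C$ is proportional to $W_{\lambda_C}$ on $C$ and $0\le f_{\lambda_C}\le1$, we also have $\nu_C(y)\le e^\beta/|C|$. This proves (a). Part (b) follows from the bound on the second term and Markov's inequality.
\end{proof}

The key fact is that intersecting $C$ with a typical neighborhood raises the potential only slightly, however many tests there are.

\begin{lemma}\label{step}
Let $C\subset U$ be nonempty, let $\theta=\max_S\nu_C(S)$ and let $h>0$. Suppose that
\[
\Phi(C)+\beta\theta+ph+1\le t/25 .
\]
Then there is a set $X(C)\subset U$ of size at most $e^{-t/2}|U|$ with the following property. If $x\in U\setminus X(C)$ and $\rho=\nu_C(U\setminus\Gamma(x))$ satisfies $\Ent(\rho)+\rho\log(2/c)\le h$, then
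\[
\Phi(C\cap\Gamma(x))\le\Phi(C)+h .
\]
\end{lemma}

\begin{proof}
For a distribution $\lambda$ on the tests, let $P_\lambda$ be the law of a family $Z=(Z_S)$ of independent Poisson variables with means $\beta\lambda(S)$. Let $C_Z$ be obtained from $C$ by removing every test $S$ with $Z_S>0$. Under $P_\lambda$, a vertex $y\in C$ lies in $C_Z$ with probability $e^{-\beta f_\lambda(y)}$.

Say that $x$ {\it spoils} $Z$ if $\mu(C_Z)\ge e^{-t}$ and $|C_Z\cap\Gamma(x)|<c|C_Z|$. Each $Z$ is spoiled by fewer than $e^{-t}|U|$ vertices. Write $P=P_{\lambda_C}$, and let $X(C)$ be the set of $x\in U$ with $P(x\text{ spoils }Z)>e^{-t/2}$. By Markov's inequality, $|X(C)|\le e^{-t/2}|U|$. Fix $x$ as in the statement and put $C'=C\cap\Gamma(x)$.

We first show that
\begin{equation}\label{share}
W_\lambda(C')\ge\frac c2\,W_\lambda(C)\qquad\text{whenever}\qquad\beta D(\lambda\|\lambda_C)\le ph .
\end{equation}
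Fix such a $\lambda$. Choose $y\sim\mu$ and $Z\sim P_\lambda$ independently, and condition on the event $y\in C_Z$, which has probability $W_\lambda(C)$. Let $\sigma$ and $Q$ be the resulting laws of $y$ and $Z$. Then $\sigma$ is proportional to $W_\lambda$ on $C$, so we must show that $\sigma(C')\ge c/2$. Given $Z$, the vertex $y$ is uniform on $C_Z$. Given $y$, the variables $Z_S$ are independent. They vanish if $y\in S$ and are Poisson with mean $\beta\lambda(S)$ otherwise.

Since $\sigma$ minimizes $J(\cdot,\lambda)$ among measures on $C$, comparison with $\nu_C$ gives
\begin{equation}\label{mass}
-\log W_\lambda(C)=D(\sigma\|\mu)+\beta\,\EE_\sigma f_\lambda\le D(\nu_C\|\mu)+\beta\theta\le\Phi(C)+\beta\theta .
\end{equation}
The relative entropy of a Poisson law of mean $a$ with respect to one of mean $b$ is $a\log(a/b)-a+b\ge0$. Hence the law of $Z$ given $y$ has relative entropy at most $\beta D(\lambda\|\lambda_C)+\beta f_{\lambda_C}(y)$ with respect to $P$. Also, $\lambda_C\le2\lambda+2(\sqrt{\lambda_C}-\sqrt\lambda)^2$, so \eqref{facts} gives $f_{\lambda_C}(y)\le2f_\lambda(y)+2D(\lambda\|\lambda_C)$. By convexity and \eqref{mass},
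\[
D(Q\|P)\le3\beta D(\lambda\|\lambda_C)+2\beta\,\EE_\sigma f_\lambda\le3ph+2(\Phi(C)+\beta\theta)\le\frac{3t}{25}-1 .
\]
As $x\notin X(C)$, the second bound in \eqref{facts} now shows that $Q(x\text{ spoils }Z)\le1/4$. Furthermore, by \eqref{mass},
\[
Q\big(\mu(C_Z)<e^{-t}\big)\le e^{-t}/W_\lambda(C)\le1/4 .
\]
So $|C_Z\cap\Gamma(x)|\ge c|C_Z|$ with $Q$-probability at least $1/2$. This proves \eqref{share}. In particular, $C'$ is nonempty.

For the same $\lambda$, the log-sum inequality and \eqref{share} give
\begin{align*}
\sum_y\nu_C(y)\log\frac{\nu_C(y)}{W_\lambda(y)}
&\ge(1-\rho)\log\frac{1-\rho}{W_\lambda(C')}+\rho\log\frac{\rho}{W_\lambda(C)}\\
&\ge-\log W_\lambda(C')-\Ent(\rho)-\rho\log(2/c).
\end{align*}
Together with \eqref{saddle}, this shows that
\begin{equation}\label{ball}
g_{C'}(\lambda)\le J(\nu_C,\lambda)+h=\Phi(C)+h-\frac\beta pD(\lambda\|\lambda_C)
\qquad\text{whenever}\qquad\beta D(\lambda\|\lambda_C)\le ph .
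\end{equation}

Finally, suppose that $\beta D(\lambda\|\lambda_C)>ph$. Choose $\lambda'$ on the segment from $\lambda_C$ to $\lambda$ with $\beta D(\lambda'\|\lambda_C)=ph$. By \eqref{ball},
\[
g_{C'}(\lambda')\le\Phi(C)=g_C(\lambda_C)\le g_{C'}(\lambda_C),
\]
so concavity gives $g_{C'}(\lambda)\le\Phi(C)$. Therefore $\Phi(C')=\max_\lambda g_{C'}(\lambda)\le\Phi(C)+h$.
\end{proof}

\section{Embedding in a nearly complete graph}\label{sec:dense}

To embed a $k$-degenerate graph greedily in a $(t,c)$-dense set, we need $t\ge k\log(1/c)$. We now show that if the set is also nearly complete, then $t$ may be much smaller than $k$. At the same time, $c$ may be exponentially smaller than the density of non-edges.

\begin{lemma}\label{denselemma}
There is a constant $L_0$ such that the following holds for $L_0\le L\le k^{1/10}$. Let $U$ be a $(k/L,e^{-L})$-dense set with $ne^{k/L}\le|U|\le e^k$, and suppose that every vertex of $U$ has at most $L^{-9}|U|$ non-neighbors in $U$. Then $U$ contains every $k$-degenerate graph $H$ on $n$ vertices.
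\end{lemma}

\begin{proof}
Let $\pi$ be the law of $U\setminus\Gamma(z)$ for a uniformly random $z\in U$. We use the potential with
\[
t=\frac kL,\qquad c=e^{-L},\qquad\beta=\frac{kL^5}{100},\qquad p=2kL^6,\qquad h=\frac1{200L^7}.
\]
By Lemma \ref{basic}, $\Phi(U)\le k/(100L^4)$.

Consider any set $C$ with $\Phi(C)\le k/L^4$, so that $\Phi(C)/\beta\le100L^{-9}$. Every test has probability at least $e^{-k}$. Hence Lemma \ref{basic}(b) gives
\[
\theta=\max_S\nu_C(S)\le100L^{-9}+k/p\le L^{-6}.
\]
Thus $\beta\theta\le t/100$ and $ph=t/100$, and Lemma \ref{step} applies to $C$.

Call $x\in U$ {\it costly} for $C$ if $x\in X(C)$ or $\nu_C(U\setminus\Gamma(x))>\rho_0$, where $\rho_0=L^{-8}/400$. By Lemmas \ref{basic}(b) and \ref{step}, the proportion of costly vertices is at most
\begin{equation}\label{costly}
e^{-t/2}+e^{-p\rho_0/2}\le2e^{-k/(400L^2)}.
\end{equation}
We have $\Ent(\rho_0)+\rho_0\log(2/c)\le2L\rho_0=h$. So, if $x$ is not costly, then $\Phi(C\cap\Gamma(x))\le\Phi(C)+h$.

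Even a costly vertex does limited harm. For any $x\in U$, let $\nu'$ be $\nu_C$ conditioned on $\Gamma(x)$, a set of $\nu_C$-measure at least $1-\theta$. Then $(1-\theta)D(\nu'\|\mu)\le D(\nu_C\|\mu)+\log2$, and $\nu'(S)\le\nu_C(S)+2\theta^2$ for every test $S$. Therefore
\[
\Phi(C\cap\Gamma(x))\le\Psi(\nu')\le\Phi(C)+2\theta\Phi(C)+2+2\beta\theta^2\le\Phi(C)+k/L^7 .
\]

Order the vertices of $H$ so that each has at most $k$ parents, and embed them in turn. At any time, the candidate set $C_v$ of an unembedded vertex $v$ is the common neighborhood in $U$ of the images of its embedded parents. Each vertex is mapped to a uniformly random unused candidate. We say that $v$ is {\it hit} when a parent of $v$ is mapped to a vertex which is costly for the current set $C_v$. We stop if some vertex has been hit $m=L^3/2$ times. Until then, every candidate set satisfies
\[
\Phi(C_v)\le\frac k{100L^4}+kh+\frac{mk}{L^7}\le\frac k{L^4},
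\]
and so it has at least $e^{-k/L^4}|U|\ge2n$ elements.

It follows that each image is uniform on a set of size at least $\frac12e^{-k/L^4}|U|$. By \eqref{costly}, whatever the history, a given parent hits $v$ with probability at most $e^{-k/(500L^2)}$. The probability that $v$ is hit $m$ times is therefore at most
\[
\big(ke^{-k/(500L^2)}\big)^m\le e^{-kL/2000}<1/n .
\]
Hence, with positive probability, we never stop and all of $H$ is embedded.
\end{proof}

\section{Embedding across several dense sets}\label{sec:join}

Our second embedding lemma is an analogue for degenerate graphs of the embedding lemma of \cite{CFS12}. There, a graph of bounded degree is divided into pieces of smaller degree, and the pieces are embedded one after another in sets which are almost completely joined to each other.

A degenerate graph can also be divided into pieces of smaller degeneracy. However, a vertex may have very many neighbors in another piece, so the pieces have to be embedded together. A candidate set is then a tiny fraction of its part, and a single vertex from another part may be adjacent to none of it.

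We deal with this by embedding the pieces independently of each other, several times over. Independence lets us use the potential to show that a conflict between pieces has probability at most $1/2$ in each attempt. The few vertices for which every attempt produces a conflict are moved to a reserve part. These vertices form small clusters, as in Beck's algorithmic approach to the local lemma \cite{B91}, and so the dependence that they introduce is small.

\begin{lemma}\label{joinlemma}
Let $k$ be a sufficiently large integer, let $n\le e^k$, and put $L=\log^2k$ and $t=k/L$. Suppose that a graph $G$ has at least $L^{14}$ vertex sets, called parts and not necessarily disjoint, such that
\begin{itemize}
\item each part is $(t,e^{-L})$-dense and has at least $ne^t$ vertices, and
\item each vertex of one part has at most $k^{-2}|A|$ non-neighbors in any other part $A$.
\end{itemize}
Then $G$ contains every $k$-degenerate graph $H$ on $n$ vertices.
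\end{lemma}

\begin{proof}
Put $m=k/L^4$, and note that $(4k+1)^2\le e^{L/10}$. The proof has four steps.

\medskip
\noindent{\bf Step 1:} We embed $H$ in rounds, each of which uses at most $5L^4$ new parts. In this step we reduce the lemma to the following statement about a single round.

\begin{claim}\label{round}
Suppose that some vertices of $H$ have been embedded in the parts used so far. Let $F$ be an ordered set of unembedded vertices, each of which has at most $4k$ neighbors that are either embedded or earlier in $F$. Then there is a random procedure which declares some vertices of $F$ to have failed and extends the embedding to all the others, using at most $5L^4$ new parts. Each vertex fails with probability at most $2e^{-m}$.
\end{claim}

Following Lee \cite{L17}, we divide $H$ into layers. The lowest layer consists of the vertices of degree at most $4k$. We delete it and repeat. At least half of the remaining vertices are removed each time, so there are at most $2k$ layers. Each vertex has at most $4k$ neighbors in its own and higher layers. Group the layers into at most $3L^5$ {\it bands}, each consisting of at most $m/L$ consecutive layers. We embed the bands from the top down.

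Let $F$ be the set of unembedded vertices in the current band. We maintain the property that if $u\in F$, then $F$ contains every neighbor of $u$ in a lower layer of the band. Claim \ref{round} then applies to $F$, ordered from the top layer down. After applying it, let $F'\subset F$ consist of the failed vertices and of all vertices of the band that can be reached from one of them by a path descending through the layers. A given vertex can be reached in this way from at most $(4k+1)^{m/L}\le e^{m/20}$ vertices, including itself. Hence $|F'|\le e^{-m/2}|F|$ for some outcome. We fix this outcome, discard any images of vertices of $F'$, and continue with $F'$ in place of $F$.

As $n\le e^k$, each band is finished within $3L^4$ rounds. In total we use at most $45L^{13}\le L^{14}$ parts. It remains to prove Claim \ref{round}.

\medskip
\noindent{\bf Step 2:} We describe the measures from which images will be drawn. Let $A$ be a part and let $\pi$ be a distribution on subsets of $A$ of size at most $|A|/16$. We use the potential on $A$ with
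\[
c=e^{-L},\qquad\beta=\frac t{100},\qquad p=\frac t{200L},\qquad h=2L .
\]
For a set $Q\subset A$, let $C=A\cap\Gamma(Q)$. If $\Phi(C)\le\beta/8$, put $\nu[Q]=\nu_C$. Otherwise, say that $Q$ is {\it stuck} and let $\nu[Q]$ be uniform on $A$. In both cases, by Lemma \ref{basic}(a),
\begin{equation}\label{atoms}
\nu[Q](y)\le e^{t/50}/|A|\le1/(4n)\qquad\text{for all }y .
\end{equation}
Call a pair $(Q,S)$ {\it bad} if $Q$ is stuck or $\nu[Q](S)>1/4$.

\begin{claim}\label{badpair}
Let $Q$ consist of at most $k/L^3$ random vertices of $A$. Suppose that each of them, conditioned on the earlier ones, takes any given value with probability at most $e^{t/50}/|A|$. If $S\sim\pi$ is independent of $Q$, then $(Q,S)$ is bad with probability at most $\delta=2e^{-k/(1600L^2)}$.
\end{claim}

To prove this, start with $C=A$, for which $\Phi(C)\le\beta/16$. Intersect $C$ with the neighborhoods of the vertices of $Q$ one at a time. As long as $\Phi(C)\le\beta/8$, the hypothesis of Lemma \ref{step} holds, since $\theta\le1$ and $ph=t/100$. Moreover, $\Ent(\rho)+\rho\log(2/c)\le h$ for every $\rho\in[0,1]$.

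The probability that some vertex of $Q$ lands in the current set $X(C)$ is at most $ke^{t/50-t/2}\le e^{-p/8}$. If none does, the final potential is at most $\beta/16+hk/L^3\le\beta/8$. In that case, by Lemma \ref{basic}(b), $\nu[Q](S)>1/4$ with probability at most $e^{-p/8}$. Since $p/8=k/(1600L^2)$, Claim \ref{badpair} follows.

\medskip
\noindent{\bf Step 3:} We define the distributions of tests, using a model in which the parts do not interact.

From now on, parents are earlier neighbors in $F$. The neighbors that were embedded before this round are called {\it old}. Divide $F$ into $b=4L^3$ classes by placing each vertex, in order, in a class containing the fewest of its parents. Each vertex then has at most $k/L^3$ parents in its own class.

Let $r=L$. We take $rb$ new parts $A_{i,a}$, for $1\le i\le r$ and $1\le a\le b$, and one more new part $E$ as a reserve. For a vertex $v$ in class $a$, write $A_i(v)=A_{i,a}$ for $1\le i\le r$, and $A_0(v)=E$.

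A {\it cluster} for $v$ is a possibly empty set $K\subset F$ of earlier vertices, each of which can be reached from $v$ by repeatedly passing to a parent in $K$. A cluster of size $j$ is determined by a depth-first search with $2j$ moves, so there are at most $(4k+1)^{2j}$ of them. Let $\cK_v$ be the family of clusters for $v$ of size less than $m$. Then $|\cK_v|\le(4k+1)^{2m}$.

We define distributions $\pi_{i,v}$ on subsets of $A_i(v)$, for $0\le i\le r$, by induction along the order of $F$. Each determines measures $\nu_{i,v}[\,\cdot\,]$ and a notion of bad pair as in Step 2.

Suppose that this has been done for all vertices before $v$, and let $K\in\cK_v$. The {\it free model} $\PP_K$ goes through the vertices $u$ before $v$ in order. For each, it draws
\[
x_i(u)\sim\nu_{i,u}[Q_i(u)]\quad\text{for }1\le i\le r,
\qquad\text{and also}\qquad
x_0(u)\sim\nu_{0,u}[Q_0(u)]\quad\text{if }u\in K,
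\]
independently given the past. Here
\begin{align*}
Q_i(u)&=\{x_i(w):w\text{ is a parent of }u\text{ in the class of }u\}\qquad(1\le i\le r),\\
Q_0(u)&=\{x_0(w):w\text{ is a parent of }u\text{ in }K\}.
\end{align*}
Define $Q_i(v)$ by the same formulas. Now form the list consisting of the images of the old neighbors of $v$ and all the vertices $x_j(w)$ drawn for parents $w$ of $v$. Omit the entries that make up $Q_i(v)$. Let $S_i(v)$ be the set of vertices of $A_i(v)$ which are non-adjacent to some remaining entry.

There are at most $4k(r+1)$ remaining entries, and each was taken from a part other than $A_i(v)$. Hence $|S_i(v)|\le|A_i(v)|/16$. We let $\pi_{i,v}$ be the law of $S_i(v)$ when $K$ is chosen uniformly from $\cK_v$ and the model $\PP_K$ is then run. This completes the induction.

Under $\PP_K$, the draws made in different parts form independent processes, so $Q_i(v)$ and $S_i(v)$ are independent. For $i\ge1$, the process in $A_i(v)$ does not depend on $K$. Thus $Q_i(v)$ and $S_i(v)$ remain independent when $K$ is random, and Claim \ref{badpair} applies by \eqref{atoms}. For $i=0$, the set $S_0(v)$ has law $\pi_{0,v}$ under every $\PP_K$, and $Q_0(v)$ consists of fewer than $m$ vertices. So Claim \ref{badpair} applies for each $K$. In both cases,
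\begin{equation}\label{free}
\sum_{K\in\cK_v}\PP_K\big((Q_i(v),S_i(v))\text{ is bad}\big)\le|\cK_v|\,\delta .
\end{equation}

\medskip
\noindent{\bf Step 4:} We now run the actual procedure and compare it with the free model.

We process the vertices of $F$ in order. Some will be declared {\it displaced}, and $x_0(u)$ will be drawn only for these. When we reach $v$, let $K_v$ be the set of vertices that can be reached from $v$ by repeatedly passing to a displaced parent. Define $Q_i(v)$ and $S_i(v)$ as in Step 3, with $K=K_v$. We say that $v$ {\it fails} if $|K_v|\ge m$, or if $(Q_i(v),S_i(v))$ is bad for some $0\le i\le r$.

Whether or not $v$ fails, we draw $x_i(v)\sim\nu_{i,v}[Q_i(v)]$ independently for $1\le i\le r$. Suppose that $v$ does not fail. Call a vertex of $A_i(v)$ {\it available} if it is not in $S_i(v)$ and is not yet the image of a vertex of $H$. By \eqref{atoms}, each measure $\nu_{i,v}[Q_i(v)]$ gives weight at least $1/2$ to the available vertices. If some $x_i(v)$ is available, we map $v$ to the first such. If none is, we declare $v$ displaced, draw $x_0(v)$ from $\nu_{0,v}[Q_0(v)]$ conditioned on being available, and map $v$ to $x_0(v)$.

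This extends the embedding. Indeed, suppose that $v$ is mapped to $x_i(v)$. Then $x_i(v)$ is adjacent to all of $Q_i(v)$, as this set is not stuck. It is adjacent to every other entry of the list from Step 3, as it is not in $S_i(v)$. That list includes the images of the old neighbors of $v$ and of all its parents that did not fail.

It remains to bound the probability that $v$ fails. Whatever the history, a vertex is displaced with probability at most $2^{-r}$. If $|K_v|\ge m$, then some cluster for $v$ of size exactly $m$ consists of displaced vertices. Hence
\[
\PP(|K_v|\ge m)\le(4k+1)^{2m}2^{-rm}\le e^{-m}.
\]

Next, fix $K\in\cK_v$, and prescribe values for all the variables drawn in the model $\PP_K$. Consider the event that $K_v=K$ and that these variables take their prescribed values in the actual procedure. On this event, each $u\in K$ is displaced, and its displaced parents are exactly its parents in $K$.

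Expose the vertices $u$ before $v$ one at a time, and suppose that the history so far is consistent with this event. For $i\ge1$, the conditional law of $x_i(u)$ is the same as in $\PP_K$. For $u\in K$, the set $Q_0(u)$ is also the same as in $\PP_K$. So, given the other draws for $u$, the probability that $u$ is displaced and $x_0(u)$ takes its prescribed value is at most twice the corresponding probability in $\PP_K$. Multiplying these bounds, we see that the event has probability at most $2^{|K|}$ times the $\PP_K$-probability of the prescribed values.

Given that $K_v=K$, the prescribed values determine all the pairs $(Q_i(v),S_i(v))$. Summing over the values that make one of these pairs bad and using \eqref{free}, we obtain
\[
\PP(v\text{ fails and }|K_v|<m)\le2^m(r+1)(4k+1)^{2m}\delta\le e^{k/L^3-k/(1600L^2)}\le e^{-m}.
\]
This proves Claim \ref{round}, and with it the lemma.
\end{proof}

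\section{Ramsey numbers of degenerate graphs}\label{sec:proof}

Throughout this section, $k$ is a sufficiently large integer, $\ell=\log\log k$, and $H$ is a $k$-degenerate graph on $n$ vertices. We fix a red-blue coloring of $K_N$, where $N\le e^k$, with no monochromatic copy of $H$.

\begin{definition}
A color is {\it $(s,c)$-sparse} if no set with at least $ne^{2s}$ vertices is $(s,c)$-dense in that color.
\end{definition}

This property is preserved when $s$ or $c$ is increased. By Lemma \ref{denselemma}, if one color is somewhat sparse, then the other is exponentially sparser.

\begin{lemma}\label{boost}
Let $L\le k^{1/10}$ be sufficiently large and let $s\ge1$. If one color is $(s,L^{-27})$-sparse, then the other is $(s',e^{-L})$-sparse, where $s'=45s\log L+k/L$.
\end{lemma}

\begin{proof}
Suppose that red is $(s,L^{-27})$-sparse, the other case being the same. Let $|U|\ge ne^{2s'}$ and $\rho=L^{-9}$. Then $|U|\ge\rho^{-7s}$ and $\rho^{5s}|U|\ge ne^{s'}\ge ne^{2s}$. So Lemma \ref{sparseset} gives a set $U'\subset U$ of size at least $\rho^{5s}|U|\ge ne^{k/L}$ in which every vertex has at most $L^{-9}|U'|$ red neighbors. As there is no blue copy of $H$, Lemma \ref{denselemma} shows that $U'$ is not $(k/L,e^{-L})$-dense in blue. Since $e^{-k/L}|U'|\ge e^{-s'}|U|$, the set $U$ is not $(s',e^{-L})$-dense in blue.
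\end{proof}

We apply this twice and then use Lemma \ref{joinlemma}.

\begin{lemma}\label{key}
If red is $(s,\ell^{-81})$-sparse for some $s\ge1$, then
\[
\log N\le\log n+O\big(s\ell^2\log\ell+k/\ell\big).
\]
\end{lemma}

\begin{proof}
Put $L=\log^2k$ and $t=k/L$. By Lemma \ref{boost} with parameter $\ell^3$, blue is $(s_1,e^{-\ell^3})$-sparse, where $s_1=135s\log\ell+k/\ell^3$. As $e^{-\ell^3}\le L^{-27}$, we may apply the lemma again with parameter $L$. This shows that red is $(s_2,e^{-L})$-sparse, where $s_2=90\ell s_1+t$.

Let $u=5(t+1)\log2k$. We claim that every set $W$ with $|W|\ge ne^{2u}$ has a subset $W^*$ of size at least $e^{-u}|W|$ which is $(t+1,e^{-L})$-dense in blue. Suppose not. Then Lemma \ref{sparseset} applies to blue with $t+1$ in place of $s$ and $\rho=1/(2k)$, since $\rho^3\ge e^{-L}$. It gives a set $U'$ with $|U'|\ge2n$ in which every vertex has at most $|U'|/(2k)$ blue neighbors. Any $k$ vertices of $U'$ then have at least $n$ common red neighbors in $U'$. So $H$ can be embedded greedily in red, a contradiction.

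Let $j=\lceil14\log_2L\rceil$, and suppose that
\begin{equation}\label{large}
\log N\ge\log n+j(s_2+1)+2s_2+2u .
\end{equation}
Then Lemma \ref{tree} applies to the red graph on all $N$ vertices. It gives $2^j\ge L^{14}$ sets $W_a^*$, each of size at least $ne^u$ and $(t+1,e^{-L})$-dense in blue, with red density at most $2^{j+1}e^{-L}$ between any two of them.

Let $A_a$ be the set of vertices of $W_a^*$ with at most $|W_b^*|/(2k^2)$ red neighbors in $W_b^*$ for every $b\ne a$. The proportion of $W_a^*$ that is lost is at most $2^j\cdot2k^2\cdot2^{j+1}e^{-L}\le1/2$. Therefore $A_a$ has at least $ne^t$ vertices and is $(t,e^{-L})$-dense in blue. Each of its vertices has at most $k^{-2}|A_b|$ red neighbors in $A_b$, for every $b\neq a$. By Lemma \ref{joinlemma}, there is a blue copy of $H$, a contradiction.

Hence \eqref{large} is false. Since $j=O(\ell)$ and $u=O(k/\log k)$, the lemma follows.
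\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $C$ be large in terms of $\epsilon$, let $N$ be the integer part of the stated bound and let $k=\lceil\log N\rceil$. Suppose that some coloring of $K_N$ has no monochromatic copy of $H$.

We have $k\ge k_0:=\frac12Cd(\log\log d)^7$, and $\log\log k_0=O(\log\log C\cdot\log\log d)$. The function $x/(\log\log x)^7$ is increasing for large $x$, so $d\le k/\ell^7$ once $C$ is large. Put $s=k\ell^{-2.2}$ and $c=\ell^{-81}$. Then
\[
s^3=k^3\ell^{-6.6}\ge2000\,dk^2\log(1/c),
\]
so red is $(s,c)$-sparse by Lemma \ref{base}(ii). Lemma \ref{key} gives
\[
\log N\le\log n+O(k\ell^{-0.2}\log\ell).
\]
But $\log N\ge k-1$ and $\log n\le(k+1)/(1+\epsilon)$. This is a contradiction when $C$, and hence $k$, is large enough in terms of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\log n\ge d^2$, then Theorem \ref{main1} with $\epsilon=1$ gives $\log r(H)=O(\log n)$. So suppose that $\log n<d^2$. Put
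\[
w=\log\log d\cdot\log\log\log d,\qquad k=\lfloor C(d+\log n)w^2\rfloor,\qquad N=\lfloor e^k\rfloor,
\]
where $C$ is a large constant. Then $d\le k\le Cd^3$, and so $\ell\log\ell=O((\log\log C)^2w)$.

Suppose that some coloring of $K_N$ has no monochromatic copy of $H$. By Lemma \ref{base}(i), red is $(s,\ell^{-81})$-sparse with $s=81d\log\ell+\log2n$. Lemma \ref{key} now gives
\[
k-1\le O\big((d+\log n)(\ell\log\ell)^2+k/\ell\big)=O\Big(\frac{(\log\log C)^4}{C}+\frac1\ell\Big)k ,
\]
which is false when $C$ is large.
\end{proof}

\section{Concluding remarks}

Our bounds also give a single color which contains all $d$-degenerate graphs on $n$ vertices. Indeed, if red missed one such graph and blue missed another, their disjoint union would be a $d$-degenerate graph on $2n$ vertices with no monochromatic copy.

The factor $(\log\log d)^2$ in Theorem \ref{main2} comes from two nested uses of Lemma \ref{tree}, each of depth about $\log\log d$. The inner one produces the nearly complete set for Lemma \ref{denselemma}, and the outer one produces the parts for Lemma \ref{joinlemma}. To remove the loss by this approach, one would like a version of Lemma \ref{joinlemma} with a bounded number of parts and a small constant density of non-edges between them. Our proof does not give this, since it needs a typical vertex to have no conflict with any of its parents.

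We do not know how to replace $n^{1+\epsilon}$ by a linear term. In a linear bound, the vertices of very high degree must be handled inside much smaller sets than the rest of the graph, and our argument might favor different colors at different scales. In particular, Conlon, Fox and Sudakov \cite{CFS12} asked whether their bound extends to $p$-arrangeable graphs. These graphs are $p$-degenerate, so Theorem \ref{main1} gives a better dependence on $p$ than $2^{O(p\log p)}$, but only with a nearly linear dependence on $n$.

Finally, both Lemma \ref{boost} and Lemma \ref{key} use the fact that a pair which is sparse in one color is dense in the other. The theorem of Dragani\'c and Sudakov holds for any number of colors, and it would be interesting to know whether Theorems \ref{main1} and \ref{main2} do as well.

\end{document}
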